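# Estimating $\widehat{HF}$ by factoring random mapping classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordered Floer theory computes $\widehat{HF}$ of a three-manifold from a factorization of the gluing map of a Heegaard splitting. We study the outcome when the factors are chosen at random. In every genus $g\ge2$, we show that $\log\dim\widehat{HF}$ satisfies a strong law of large numbers and a non-degenerate central limit theorem, and that its growth rate strictly exceeds that of the first homology. The results also apply to random integer homology spheres.

## 1. Introduction

Ozsváth and Szabó associate to a closed, oriented three-manifold $Y$ a finite-dimensional vector space $\widehat{HF}(Y)$, which we take over $\mathbb F=\mathbb Z/2$ [OS04a]. Lipshitz, Ozsváth and Thurston compute it by factoring the gluing map of a Heegaard splitting into elementary mapping classes [LOT14]. One starts with the bordered module of a handlebody and tensors with one bimodule for each factor, passing to homology along the way.

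A random factorization gives a random three-manifold in the sense of Dunfield and Thurston [DT06]. Dunfield has posed the general problem of finding how three-manifold invariants are distributed in this model [Dun]. There are answers for ordinary homology [DT06, Riv14], Heegaard distance [Mah10], quantum invariants [DW11], the Casson invariant [LMW16] and hyperbolic volume [Via21].

In this paper we solve the problem for the dimension of $\widehat{HF}$, on the logarithmic scale. We treat the tensor product of [LOT14] as if it were a product of random matrices. The difficulty is that passing to homology could cancel almost everything, and the Euler characteristic gives too weak a bound on this cancellation. For homology spheres it gives only $\dim\widehat{HF}\ge1$.

### 1.1. Random gluings

Fix a closed, oriented surface $\Sigma$ of genus $g\geq2$, with mapping class group $G$. All three-manifolds are compact, connected and oriented. A *left piece* is a three-manifold $X$ with boundary identified with $\Sigma$, and a *right piece* $Z$ has boundary identified with $-\Sigma$. We write gluing as juxtaposition, so that $X\phi Z$ is the closed manifold obtained by inserting the mapping cylinder of $\phi\in G$ between $X$ and $Z$. A piece is a *rational handlebody* if its first Betti number is $g$. Fix a left handlebody $H$, and let $\bar H$ be its mirror image.

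**Definition 1.1.** A probability measure $\mu$ on $G$ is *ample* if its support is finite and generates a semigroup containing an infinite normal subgroup of $G$.

For example, the support may be a finite symmetric generating set of $G$, of a finite-index subgroup, or (for $g\ge3$) of the Torelli group. Let $w_n$ be the product of the first $n$ terms of a sequence of independent elements with law $\mu$.

**Theorem 1.** *Let $\mu$ be ample. There are constants $\Lambda>0$ and $\sigma>0$, depending only on $\mu$, with the following properties. Let $X$ and $Z$ be rational handlebodies, and put $Y_n=Xw_nZ$.*

1. *Almost surely, $\frac1n\log\dim\widehat{HF}(Y_n)\to\Lambda$. For each $\epsilon>0$, the probability that this quantity differs from $\Lambda$ by more than $\epsilon$ decays exponentially in $n$.*
2. *The random variables*
$$\frac{\log\dim\widehat{HF}(Y_n)-\Lambda n}{\sigma\sqrt n}$$
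*converge in law to a standard Gaussian.*

When $X$ and $Z$ are handlebodies and $\mu$ generates $G$, this is the Dunfield–Thurston model. When $XZ=S^3$ and $\mu$ generates the Torelli group, the $Y_n$ are random integer homology spheres. Their Floer homology therefore grows exponentially, although their Casson invariants grow at most quadratically [BFP07].

### 1.2. Comparison with ordinary homology

Fix a symplectic basis of $H_1(\Sigma)$ adapted to $H$, and declare it orthonormal. Set
$$P(\phi)=\log\|\wedge^g\phi_*\|,\qquad \lambda=\lim_{n\to\infty}\tfrac1n\,\mathbb E\,P(w_n)\ \geq 0 .$$
Thus $\lambda$ is the sum of the $g$ largest Lyapunov exponents of the action on homology.

**Theorem 2.** *For every ample $\mu$ we have $\Lambda>\lambda$. Consequently, there is an $\epsilon>0$ such that, when $X$ and $Z$ are handlebodies,*
$$\dim\widehat{HF}(Y_n)\ \ge\ e^{\epsilon n}\,|\mathrm{Tors}\,H_1(Y_n;\mathbb Z)|$$
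*outside an event of exponentially small probability.*

So a random three-manifold misses the equality defining an L-space by an exponential factor. For comparison, 47% of the manifolds in Dunfield's census are L-spaces [Dun20]. The analogue of Theorem 2 fails in genus one, where the manifolds are lens spaces.

### 1.3. The size of a bordered module

The first step in the proofs compares the modules that arise during the algorithm of [LOT14] with invariants of closed manifolds.

**Theorem 3.** *There are a finite set $E\subset G$ and a constant $C$ with the following properties. For left and right pieces put*
$$|X|=\max_{f\in E}\dim\widehat{HF}(Xf\bar H),\qquad |Z|=\max_{f\in E}\dim\widehat{HF}(HfZ).$$
*Then for all $X$ and $Z$,*
$$C^{-1}|X|\le\dim H_*(\widehat{CFA}(X))\le C|X|\qquad\text{and}\qquad \dim\widehat{HF}(XZ)\le C\,|X|\,|Z| .$$

The second step shows that a short random word, inserted between $X$ and $Z$, nearly reverses the last inequality. For this we find mapping classes whose effect on Floer homology resembles that of a connected sum.

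### 1.4. Organization

Section 2 collects the Floer-theoretic background. Theorem 3 is proved in Section 3. In Section 4 we construct the mapping classes just mentioned, and in Section 5 we use them to bound cancellation in a random product. Theorems 1 and 2 are proved in Section 6.

### 1.5. Further remarks

For a symmetric measure generating $G$, Viaggi showed that $\mathrm{vol}(Hw_n\bar H)/n$ converges almost surely to a positive constant [Via21]. By Theorem 1, the ratio of $\log\dim\widehat{HF}$ to hyperbolic volume then also converges almost surely to a positive constant. We do not have a formula for $\Lambda$.

The closest earlier results on growth concern other situations. Hedden and Mark obtained linear lower bounds under repeated twisting along the binding of an open book [HM18]. For torus boundary, dimensions are intersection numbers of immersed curves [HRW24]. In the next-to-extremal weight, the ranks of the mapping class bimodules are intersection numbers of arcs [LOT13]. Heegaard splittings involve the middle weight, to which that description does not apply.

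The probabilistic part borrows three ideas. Finite families of contracting elements in general position come from Abels, Margulis and Soifer [AMS95]. We extract such a family from a convolution power of $\mu$ as Gouëzel does [Gou22]. The passage from deviation estimates to a central limit theorem follows Mathieu and Sisto [MS20].

## 2. Preliminaries

In this section we state the results from Floer theory that we need, and derive two inequalities from them. Throughout the paper, $C$ and $c$ are positive constants which may change from line to line.

### 2.1. Three numerical invariants

For a closed three-manifold $Y$, let $r(Y)=\dim\widehat{HF}(Y)$. Let $\chi(Y)$ be the order of $H_1(Y;\mathbb Z)$ if this is finite, and $0$ otherwise. Let $\rho(Y)$ be the dimension of twisted $\widehat{HF}$ with coefficients in the fraction field of $\mathbb F[H_2(Y)]$. Equivalently, $\rho(Y)$ is the dimension over the Novikov field, with twisting by any class in $H^2(Y;\mathbb R)$ that is injective on $H_2(Y;\mathbb Z)$.

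We use the following facts.

- **(F-1)** $\chi\le\rho\le r$, and $\rho=r$ when $\chi\neq0$ [OS04b].
- **(F-2)** Both $r$ and $\rho$ are unchanged by orientation reversal and are multiplicative under connected sum [OS04b].
- **(F-3)** If $Y$ is irreducible then $\rho(Y)\ge1$ [Ni13, AL19].

Since $r(S^1\times S^2)=2$, it follows that $r(Y)\ge1$ for every $Y$.

### 2.2. Surgery inequalities

Let $M$ have torus boundary. For $p\in\{r,\rho,\chi\}$ and a slope $\xi$, write $p(\xi)$ for the value of $p$ on the Dehn filling $M(\xi)$.

**Lemma 2.1.** *Let $\xi,\zeta$ be a basis of $H_1(\partial M)$, let $N$ be a non-zero integer, and let $p\in\{r,\rho,\chi\}$. Then*

- (a) $p(\xi+N\zeta)\le p(\xi)+|N|\,p(\zeta)$;
- (b) $p(\zeta)\le p(\xi)+p(\xi+N\zeta)$;
- (c) $|N|\,\rho(\zeta)\le\rho(\xi)+\rho(\xi+N\zeta)$.

*Proof.* The function $\chi$ is the absolute value of a linear function of the slope, so it satisfies (a) and (b).

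For $r$ and $\rho$ we may assume $N>0$. We use the fractional surgery triangle [OS04b, Theorem 9.14], in the form given for general $M$ in [HM18]. This exact triangle relates $\widehat{HF}(M(\xi))$, $\widehat{HF}(M(\xi+N\zeta))$ and the homology of $\mathcal C/(z^N-1)\mathcal C$. Here $\mathcal C$ is the Floer complex of $M(\zeta)$ over $\mathbb F[z^{\pm1}]$, twisted by the core of the filling.

The triangle persists when all three terms are further twisted, over the Novikov field, by a real one-cycle $\omega$ in $M$. (Compare [AP10] for $N=1$.) To see this, arrange that the attaching circles which vary are $\beta$-circles, and push $\omega$ into the $\alpha$-handlebody. The twisting is then a rank-one local system on $\mathbb T_\alpha$, and each polygon is weighted by the holonomy of its $\alpha$-edge. These weights are multiplicative under degeneration, so the associativity relations still hold. The model polygon counts which give exactness have no $\alpha$-edge, so they are unchanged.

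Take $\omega$ to be a combination of generators of $H_1(M)$ with rationally independent coefficients. Since $H_1(M)$ surjects onto the first homology of each filling, $\omega$ is injective on the second homology of each filling. So this twisting computes $\rho$ for all slopes at once.

With or without $\omega$, the complex $\mathcal C$ is finitely generated and free over a principal ideal domain. It is therefore a sum of rank-one complexes with zero differential and two-term complexes given by non-zero polynomials. Each summand contributes at least as much homology modulo $z^N-1$ as it does modulo $z-1$. This gives (b). With the twisting by $\omega$, there are $\rho(\zeta)$ summands of the first kind, and each contributes $N$. This gives (c). Finally, (a) follows by iterating the triangle with $N=1$. ∎

We will apply the lemma to a simple closed curve in $\Sigma\subset XZ$, with Dehn twist $t$, meridian $\mathfrak m$ and surface framing $\mathfrak l$. For a suitable orientation of $\mathfrak l$, surgery with slope $\mathfrak m+n\mathfrak l$ gives $Xt^nZ$.

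### 2.3. The top knot Floer group

**Lemma 2.2.** *Let $K\subset Y$ be a knot with a Seifert surface $S$ of genus $h\geq1$, and let $Y_0(K)$ be its zero-surgery. Then*
$$2\dim\widehat{HFK}(Y,K,[S],h)\le r(Y_0(K))+2h\,r(Y).$$

*Proof.* We use the knot complex $\mathcal C$ of [OS04c], summed over all $\mathrm{Spin}^c$ structures on $Y$. Let $A_s^+=\mathcal C\{\max(i,j-s)\ge0\}$ and $B^+=\mathcal C\{i\ge0\}$. Let $a_s$ be the dimension of the homology of the cone of $U$ on $A^+_s$. The corresponding number for $B^+$ is $r(Y)$.

The projection $A_s^+\to B^+$ has kernel $\mathcal K_s=\mathcal C\{i<0,\ j\ge s\}$. This has a finite filtration whose subquotient at $(i,j)$ has homology $\widehat{HFK}(Y,K,[S],j-i)$. That group vanishes for $j-i>h$, by the adjunction inequality. Hence $a_s=r(Y)$ for $s\ge h$, and symmetrically for $s\le-h$.

By the same filtration, $H_*(\mathcal K_{h-1})\cong\widehat{HFK}(Y,K,[S],h)$. The action of $U$ on this group is zero, because it factors through the acyclic subcomplex $\mathcal C\{i<-1,\ j\ge h-1\}$. Taking cones of $U$ gives
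$$2\dim\widehat{HFK}(Y,K,[S],h)\le a_{h-1}+r(Y).$$

The large surgery formula [OS04c, Section 4; OS11, Theorem 4.1] says that, for large $N$, the number $r(Y_N(K))$ is the sum of $a_s$ over $N$ consecutive values of $s$ centered at zero. With Lemma 2.1(a), this gives
$$a_{h-1}+(N-2h+1)\,r(Y)\le r(Y_N(K))\le r(Y_0(K))+N\,r(Y).$$
The lemma follows by combining the two displays. ∎

### 2.4. Bordered and sutured invariants

Fix a pointed matched circle for $\Sigma$. It gives a handle decomposition with one $0$-handle, $2g$ one-handles and one $2$-handle. The complex $\widehat{CFA}(X)$ of [LOT18] splits according to idempotents, which are indexed by the sets $\mathbf s$ of $g$ one-handles. Let $R_{\mathbf s}$ be the union of the $0$-handle and the handles in $\mathbf s$. By Zarev [Zar10],
$$H_*(\widehat{CFA}(X))\cong\bigoplus_{\mathbf s}SFH(X,\partial R_{\mathbf s}).\tag{2.3}$$
(In a bordered Heegaard diagram, close up the occupied $\alpha$-arcs and erase the others.)

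We also use two results of Juhász [Juh08, Theorems 1.3 and 1.5].

- **(S-1)** The dimension of $SFH$ of a balanced sutured manifold does not increase under decomposition along a product disk, or along a product annulus whose boundary curves are homologically non-trivial in $R_\pm$.
- **(S-2)** If $S$ is a genus $h$ Seifert surface for a knot $K\subset Y$, then the sutured complement of $S$ has $SFH\cong\widehat{HFK}(Y,K,[S],h)$.

## 3. Bordered modules and handlebody fillings

The aim of this section is to prove Theorem 3. The main point is to bound each summand in (2.3).

**Lemma 3.1.** *For each $\mathbf s$ there are a finite set $E_{\mathbf s}\subset G$ and a constant $C$ such that, for every left piece $X$,*
$$\dim SFH(X,\partial R_{\mathbf s})\le C\max_{f\in E_{\mathbf s}}r(Xf\bar H).$$

*Proof.* Write $R=R_{\mathbf s}$ and $\gamma=\partial R=\gamma_1\cup\dots\cup\gamma_\ell$. Both $R$ and its complement in $\Sigma$ are connected, with boundary $\gamma$ and Euler characteristic $1-g$. So we can glue the handlebody $R\times[0,1]$ to $X$, matching $R\times\{0\}$ and $R\times\{1\}$ with these two subsurfaces. The result is $Xf_0\bar H$ for some $f_0$ independent of $X$. In this manifold the link $\gamma$ has Seifert surface $R$, with sutured complement $(X,\gamma)$.

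Replace a neighborhood of each of $\gamma_2,\dots,\gamma_\ell$ by a trefoil exterior, so that its fiber caps off the corresponding boundary component of $R$. Call the result $Y$. The knot $K=\gamma_1\subset Y$ bounds the capped surface $S$, whose genus $h\ge1$ is independent of $X$.

The sutured complement of $S$ is obtained from $(X,\gamma)$ by attaching the product of a punctured torus and an interval along each of $\gamma_2,\dots,\gamma_\ell$. In each product in turn, decompose along the annulus over a non-separating curve, and then along a product disk joining the two new sutures. This recovers $(X,\gamma)$. By (S-1), (S-2) and Lemma 2.2,
$$\dim SFH(X,\gamma)\le C\big(r(Y)+r(Y_0(K))\big).$$

Next we remove the trefoil exteriors. Each is Seifert fibered over a disk, with singular fibers of orders $2$ and $3$. The meridian of the order $2$ fiber can be written as $\xi+\zeta$, where $\xi,\zeta$ is a basis and each of $\xi,\zeta$ meets the regular fiber once. Refilling along $\xi$ or $\zeta$ turns the trefoil exterior into a solid torus. By Lemma 2.1(a), both $r(Y)$ and $r(Y_0(K))$ are therefore bounded by sums of values of $r$ on Dehn surgeries along $\gamma\subset Xf_0\bar H$. The number of terms and the slopes are independent of $X$.

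Lemma 2.1 also shows that, for three slopes at mutual distance one, each value of $r$ is at most the sum of the other two. Moving through the Farey tessellation, we can bound the value at any fixed slope on $\gamma_i$ by a constant times the sum of the values at $\mathfrak m$ and $\mathfrak m+\mathfrak l$. Do this for each $i$. The manifolds that remain are $Xt_1^{\epsilon_1}\cdots t_\ell^{\epsilon_\ell}f_0\bar H$, where $t_i$ is the twist about $\gamma_i$ and $\epsilon_i\in\{0,1\}$. ∎

*Proof of Theorem 3.* Let $E$ be any finite symmetric set containing all the $E_{\mathbf s}$. Equation (2.3) and Lemma 3.1 give $\dim H_*(\widehat{CFA}(X))\le C|X|$. Reversing orientations gives the same bound for right pieces.

By the pairing theorem [LOT15],
$$\widehat{CF}(XZ)\simeq\widehat{CFA}(X)\boxtimes\widehat{CFDD}(\mathbb I)\boxtimes\widehat{CFA}(Z).$$
Compute the middle factor from a fixed admissible diagram for the identity, so that it is bounded. We may then replace the outer factors by $A_\infty$ structures on their homologies, as in [LOT14, Section 9]. Counting generators gives
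$$r(XZ)\le C\,\dim H_*(\widehat{CFA}(X))\,\dim H_*(\widehat{CFA}(Z)).$$
This proves the last inequality of the theorem. Taking $Z=f\bar H$ for $f\in E$ proves the remaining one. ∎

Every Lagrangian subspace of $H_1(\Sigma;\mathbb Q)$ is transverse to one of the $2^g$ coordinate Lagrangians. So we may enlarge $E$ to ensure that each left rational handlebody $X$ has $\chi(Xf\bar H)\ne0$ for some $f\in E$, and likewise on the right. Fix such a symmetric set $E$, and a constant $C_0\ge1$ with
$$r(XZ)\le C_0|X||Z|.\tag{3.2}$$
Applying (3.2) with one piece fixed shows that each $u\in G$ has a constant $C_u$ such that
$$C_u^{-1}|X|\le|Xu|\le C_u|X|,\qquad C_u^{-1}|Z|\le|uZ|\le C_u|Z|.\tag{3.3}$$

**Definition 3.4.** For $\phi\in G$, let
$$\|\phi\|=C_0\max_{e,f\in E}r(He\phi f\bar H),\qquad Q(\phi)=\log\|\phi\|\geq 0.$$

Note that $\|\phi\|=C_0\max_e|He\phi|=C_0\max_f|\phi f\bar H|$. Hence (3.2) gives
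$$Q(\phi\psi)\le Q(\phi)+Q(\psi),\qquad r(X\phi Z)\le C_0\,|X|\,\|\phi\|\,|Z|.\tag{3.5}$$

## 4. Mapping classes that imitate connected sums

In this section we find mapping classes whose insertion reverses (3.2). From now on $\mu$ is ample, and $\mathcal N$ is an infinite normal subgroup of $G$ contained in the semigroup generated by its support. Fix $d\ge1$ such that the identity is a product of $d$ elements of the support.

### 4.1. Generic fillings

**Lemma 4.1.** *There are a finitely supported probability measure $\kappa$ on $G$ and a constant $\delta_0>0$ with the following property. If $X$ and $Z$ are rational handlebodies, then each of the sets*
$$\mathcal A(X)=\{a\in\operatorname{supp}\kappa:\ \rho(Xa\bar H)\ge\delta_0|X|\},$$
$$\mathcal A(Z)=\{a\in\operatorname{supp}\kappa:\ \rho(Ha^{-1}Z)\ge\delta_0|Z|\}$$
*has $\kappa$-measure at least $99/100$.*

*Proof.* Factor each element of $E$ into Dehn twists and concatenate the lists. This gives twists $t_1,\dots,t_k$ such that every $f\in E$ has the form $t_1^{m_1}\cdots t_k^{m_k}$ with $m_i\in\{0,\pm1\}$. Put $L=100k$. Let $\kappa$ be the law of $a=t_1^{n_1}\cdots t_k^{n_k}$, where the $n_i$ are independent uniform integers in $[-L,L]$.

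Let $p$ be $r$ or $\chi$. Fix all exponents but one, and let $F(n)$ be the value of $p(Xa\bar H)$ as a function of the remaining exponent. For $m,n,n'\in[-L,L]$ with $n\ne n'$, Lemma 2.1(a) and (b) give
$$F(m)\le F(n)+2L\big(F(n)+F(n')\big)\le(4L+1)\max\{F(n),F(n')\}.$$
So for a given $m$, at most one value of $n$ has $F(n)<F(m)/(4L+1)$.

Now start from $f\in E$ and replace the exponents $m_i$ by the $n_i$ one at a time. With $\delta_0=(4L+1)^{-k}$, we find that
$$p(Xa\bar H)\ge\delta_0\,p(Xf\bar H)$$
with probability at least $1-k/(2L+1)$.

Apply this once with $p=r$ and $f$ realizing $|X|$, and once with $p=\chi$ and $f$ such that $\chi(Xf\bar H)\neq0$. With probability at least $99/100$, the manifold $Xa\bar H$ is then a rational homology sphere with $r\ge\delta_0|X|$, and (F-1) applies. The argument for $Z$ is the same, since $E$ is symmetric. ∎

### 4.2. Pinching the gluing surface

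**Lemma 4.2.** *There is an element $\theta$ of the Torelli group which is the $d$-th power of an element of $\mathcal N$ and satisfies $\rho(H\theta\bar H)\ge1$.*

*Proof.* Let $\mathcal I$ be the Torelli group. If $\mathcal N\cap\mathcal I$ were trivial, then $\mathcal N$ would commute with all separating twists. It would fix a filling collection of separating curves, and so be finite. Thus $\mathcal N\cap\mathcal I$ is a non-trivial normal subgroup of $G$. It is infinite because $\mathcal I$ is torsion-free, so it contains a pseudo-Anosov element $\theta_0$ [Iva92].

The closure $\mathcal D$ of the set of meridians of $H$ is a proper subset of the space of projective measured laminations [Mas86]. Choose a pseudo-Anosov map whose attracting lamination lies outside $\mathcal D$ and whose repelling lamination is not fixed by $\theta_0$. After conjugating $\theta_0$ by a high power of this map, both laminations of $\theta_0$ lie outside $\mathcal D$.

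The distance of the Heegaard splitting $H\theta_0^n\bar H$ then tends to infinity [Hem01, AS05]. By Haken's lemma, this manifold is irreducible for large $n$. Take $\theta=\theta_0^n$ for a large multiple $n$ of $d$, and apply (F-3). ∎

Let $T$ be the product of the Dehn twists about a complete system of $g$ meridians of $H$, and put
$$s_N=T^N\theta\,T^{-N}.$$

**Lemma 4.3.** *There is a constant $C$ such that, for all pieces $X,Z$ and all $N\ge1$,*
$$\rho(Xs_NZ)\ \ge\ N^{2g}\rho(X\bar H)\,\rho(HZ)-CN^{2g-1}|X||Z|.$$

*Proof.* The manifold $Xs_NZ$ is obtained from $X\theta Z$ by surgery on $2g$ curves, namely one copy of the meridian system on each side of $\theta$. The slopes are $\mathfrak m\pm N\mathfrak l$. Let $V_j$ be the manifold obtained by using the slope $\mathfrak l$ instead on the first $j$ curves. Let $V_j'$ be obtained from $V_j$ by changing the slope on the $j$-th curve to $\mathfrak m$.

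Surface-framed surgery on the meridian system turns $\Sigma\times[0,1]$ into $\bar H\#H$. So
$$V_0=Xs_NZ,\qquad V_{2g}=X\bar H\ \#\ H\theta\bar H\ \#\ HZ .$$
By (F-2) and Lemma 4.2, $\rho(V_{2g})\ge\rho(X\bar H)\rho(HZ)$. Lemma 2.1(c) gives $\rho(V_{j-1})\ge N\rho(V_j)-\rho(V'_j)$, and hence
$$\rho(V_0)\ge N^{2g}\rho(V_{2g})-\sum_{j=1}^{2g}N^{j-1}\rho(V_j').$$

It remains to bound the sum. By Lemma 2.1(a), $\rho(V_j')$ is at most $(N+1)^{2g-j}$ times the largest value of $\rho$ on a surgery with all slopes in $\{\mathfrak m,\mathfrak l\}$. By Lemma 2.1(b), each such value is bounded by a sum of at most $2^{2g}$ terms $\rho(XuZ)$, with $u$ in a fixed finite subset of $G$. Each of these terms is at most $C|X||Z|$, by (F-1), (3.2) and (3.3). ∎

**Proposition 4.4.** *There are constants $\delta>0$ and $N_0\ge 1$ such that, for all rational handlebodies $X,Z$, all $N\ge N_0$ and all $a\in\mathcal A(X)\cap\mathcal A(Z)$,*
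$$r(X\,as_Na^{-1}Z)\ \ge\ \delta N^{2g}\,|X|\,|Z|.$$

*Proof.* Apply Lemma 4.3 to $Xa$ and $a^{-1}Z$. Since $\kappa$ has finite support, (3.3) and (F-1) show that the left side is at least $(\delta_0^2-C/N)N^{2g}|X||Z|$. ∎

The condition on $a$ is the intersection of a condition involving only $X$ and a condition involving only $Z$. The next section depends on this separation.

## 5. Cancellation in a random product

Let $\nu_N$ be the law of $as_Na^{-1}$, where $a$ has law $\kappa$. It is supported in the Torelli group. Let $\nu_N'$ be the average of $\nu_N$ and the point mass at the identity.

**Lemma 5.1.** *Let $\nu$ be $\nu_N$ or $\nu'_N$. There are $m\ge1$ and $q\in(0,1)$ such that $\mu^{*m}\ge q\,\nu$.*

*Proof.* Each element of the finite support of $\nu$ is the $d$-th power of an element of $\mathcal N$. It is therefore a word in the support of $\mu$ whose length is a multiple of $d$. Pad these words to a common length $m$, using a word of length $d$ for the identity. ∎

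We may therefore sample the walk in blocks of $m$ steps, as follows. Each block is *marked* independently with probability $q$. The product of a marked block has law $\nu$, and the product of an unmarked block has law $(\mu^{*m}-q\nu)/(1-q)$.

**Proposition 5.2.** *There are constants $C,c>0$ such that, for all rational handlebodies $X,Z$ and all $k\ge1$,*
$$\mathbb P\Big(r(Xw_kZ)\ge e^{-Ck}|X||Z|\Big)\ge1-Ce^{-ck}.$$

*Proof.* Mark blocks using $\nu=\nu_{N_0}$. Outside an event of probability at most $Ce^{-ck}$, the number $J$ of marked blocks among the $k$ steps is at least $ck$. Condition on the positions of these blocks and on all steps outside them. The $i$-th marked block is $a_is_{N_0}a_i^{-1}$, where $a_1,\dots,a_J$ are independent with law $\kappa$.

Let $X_i$ be the part of $Xw_kZ$ to the left of the $i$-th marked block, and $Z_i$ the part to its right. Both are rational handlebodies. Call $i$ *left-bad* if $a_i\notin\mathcal A(X_i)$, and *right-bad* if $a_i\notin\mathcal A(Z_i)$.

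The piece $X_i$ depends only on $a_1,\dots,a_{i-1}$. Revealing the $a_i$ from left to right, Lemma 4.1 shows that any given $j$ indices are all left-bad with probability at most $100^{-j}$. So the probability that at least $J/2$ indices are left-bad is at most $2^J100^{-J/2}=5^{-J}$. Revealing the $a_i$ from right to left gives the same bound for right-bad indices.

Thus, with probability at least $1-2\cdot5^{-J}$, some index $i$ is neither left-bad nor right-bad. Proposition 4.4 then gives $r(Xw_kZ)\ge\delta|X_i||Z_i|$. The pieces $X_i$ and $Z_i$ differ from $X$ and $Z$ by at most $k$ steps of the walk, so $|X_i||Z_i|\ge e^{-Ck}|X||Z|$ by (3.3). ∎

We say that a family of random variables $W$ has *uniform exponential tails* if $\mathbb P(|W|>t)\le Ce^{-ct}$ for all $t>0$, with the same constants throughout the family.

**Corollary 5.3.** *The following families have uniform exponential tails.*

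1. *The defects $Q(\phi)+Q(w_n)-Q(\phi w_n)$, for $\phi\in G$ and $n\ge1$.*
2. *For fixed rational handlebodies $X$ and $Z$, the differences $Q(w_n)-\log r(Xw_nZ)$, for $n\ge1$.*

*Proof.* Since $\mu$ has finite support, (3.5) gives $Q(w_n^{\pm1})\le Cn$.

(1) The defect lies between $0$ and $Q(w_n)+Q(w_n^{-1})\le Cn$. So it suffices to show, for $1\le k\le n$, that it is at most $Ck$ with probability at least $1-Ce^{-ck}$.

Write $w_n=uv$, where $u$ consists of the first $k$ steps, and condition on $v$. Choose $e,f\in E$ with $\|\phi\|=C_0|He\phi|$ and $\|v\|=C_0|vf\bar H|$. Apply Proposition 5.2 to the pieces $He\phi$ and $vf\bar H$. With the required probability,
$$Q(\phi w_n)\ge Q(\phi)+Q(v)-Ck .$$
Since $Q(w_n)\le Q(v)+Ck$, the claim follows.

(2) The difference is bounded below by a constant, by (3.5). It is at most $Cn$, since $r\geq1$. So it suffices to prove the same estimate as in (1) for $1\le k\le n/2$.

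Write $w_n=uvu'$, where $u$ and $u'$ each have $k$ steps, and choose $e$ with $\|v\|=C_0|Hev|$. Apply Proposition 5.2 first to $u$, conditionally on $v$ and $u'$, and then to $u'$, conditionally on $v$. With probability at least $1-Ce^{-ck}$,
$$r(Xw_nZ)\ge e^{-Ck}|vu'Z|\ge e^{-Ck}\,r(Hevu'Z)\ge e^{-2Ck}|Hev| .$$
Again $Q(w_n)\le Q(v)+Ck$, and the claim follows. ∎

The next lemma will provide both the positivity of $\sigma$ and the strict inequality in Theorem 2.

**Lemma 5.4.** *For every $t>0$ there is an $N$ such that, for all $\phi,\psi\in G$, an element $b$ with law $\nu_N$ satisfies*
$$Q(\phi b\psi)\ge Q(\phi\psi)+t$$
*with probability at least $98/100$.*

*Proof.* Choose $e,f\in E$ with $\|\phi\|=C_0|He\phi|$ and $\|\psi\|=C_0|\psi f\bar H|$. Apply Lemma 4.1 and Proposition 4.4 to these two pieces. With probability at least $98/100$,
$$\|\phi b\psi\|\ge\delta C_0^{-1}N^{2g}\|\phi\|\|\psi\|\ge\delta C_0^{-1}N^{2g}\|\phi\psi\|.$$
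Now take $N$ large. ∎

## 6. Assembling the limit theorems

Write $Q_n=Q(w_n)$. By Corollary 5.3(2), it suffices to prove the assertions of Theorem 1 with $Q_n$ in place of $\log r(Y_n)$. In particular, the constants will not depend on $X$ or $Z$.

### 6.1. Growth and fluctuations

By Corollary 5.3(1),
$$0\le\mathbb EQ_n+\mathbb EQ_{n'}-\mathbb EQ_{n+n'}\le C.$$
Fekete's lemma, applied to $\mathbb EQ_n$ and to $C-\mathbb EQ_n$, gives a number $\Lambda$ such that
$$|\mathbb EQ_n-\Lambda n|\le C\quad\text{for all }n.\tag{6.1}$$

Cut the walk into consecutive blocks $b_1,b_2,\dots$ of $m$ steps each, and define $D_{J,m}$ by
$$Q_{Jm}=\sum_{j=1}^JQ(b_j)-D_{J,m}.\tag{6.2}$$
The terms $Q(b_j)$ are bounded, independent and identically distributed. If $Jm\le n<(J+1)m$, then $|Q_n-Q_{Jm}|\le Cm$. So for fixed $m$ we may restrict attention to $n=Jm$.

**Lemma 6.3.** *For each $\epsilon>0$, the probability that $|Q_n-\Lambda n|>\epsilon n$ decays exponentially in $n$.*

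*Proof.* The variable $D_{J,m}$ is the sum, over $2\le j\le J$, of the non-negative defects
$$Q(b_1\cdots b_{j-1})+Q(b_j)-Q(b_1\cdots b_j).$$
Corollary 5.3(1) applies to each of these conditionally on the earlier blocks. So there are $\tau>0$ and $C$, independent of $m$, with $\mathbb E\,e^{\tau D_{J,m}}\le C^J$. Hence
$$\mathbb P(D_{J,m}>\epsilon n/3)\le C^{n/m}e^{-\tau\epsilon n/3}.$$
Choose $m$ so large that this decays exponentially and that $|\mathbb EQ_m-\Lambda m|\le\epsilon m/3$. Hoeffding's inequality controls the sum in (6.2). ∎

Let $v_n$ be the standard deviation of $Q_n$.

**Lemma 6.4.** *There is a $\sigma\ge0$ such that $|v_n-\sigma\sqrt n|\le C$ for all $n$. Moreover, $(Q_n-\Lambda n)/\sqrt n$ converges in law to the centered Gaussian of variance $\sigma^2$.*

*Proof.* Split the $J$ blocks into two consecutive groups whose sizes differ by at most one, and continue recursively. This writes $D_{J,m}$ as a sum of defects, one for each split. At depth $i$ there are at most $2^i$ defects. They involve disjoint sets of steps, so they are independent, and their variances are uniformly bounded by Corollary 5.3(1). The standard deviation of $D_{J,m}$ is therefore at most
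$$C\sum_{2^i<J}2^{i/2}\le C'\sqrt J .$$

It follows that $(Q_{Jm}-\mathbb EQ_{Jm})/\sqrt{Jm}$ is within $C'/\sqrt m$, in $L^2$, of
$$\frac1{\sqrt{Jm}}\sum_{j=1}^J\big(Q(b_j)-\mathbb EQ_m\big).\tag{6.5}$$
In particular,
$$\Big|\frac{v_{Jm}}{\sqrt{Jm}}-\frac{v_m}{\sqrt m}\Big|\le\frac{C'}{\sqrt m}.$$
Comparing both $m$ and $m'$ with $mm'$ shows that $v_m/\sqrt m$ is a Cauchy sequence. Its limit $\sigma$ satisfies $|v_m-\sigma\sqrt m|\le C'$.

For fixed $m$, the sum (6.5) converges in law to a centered Gaussian of variance $v_m^2/m$. Let $J\to\infty$ and then $m\to\infty$, and use (6.1) to replace $\mathbb EQ_n$ by $\Lambda n$. ∎

### 6.2. The strict inequalities

We first compare $Q$ with the function $P$ of Section 1.2.

**Lemma 6.6.** *There is a constant $C$ such that, for all $\phi\in G$,*
$$\log|\mathrm{Tors}\,H_1(H\phi\bar H)|\le P(\phi)\le Q(\phi)+C.$$

*Proof.* The group $H_1(H\phi\bar H)$ is presented by a $g\times g$ block of $\phi_*$. If this block has rank $k$, then the order of the torsion subgroup divides a non-zero $k\times k$ minor. It is therefore at most $\|\wedge^k\phi_*\|$. This is at most $\|\wedge^g\phi_*\|$, because the $g$ largest singular values of a symplectic matrix are at least $1$.

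By the Cartan decomposition of the symplectic group, $\|\wedge^g\phi_*\|=|x\wedge\phi_*y|$ for some unit $g$-vectors $x,y$ representing Lagrangian subspaces. Rational Lagrangians are dense among all Lagrangians. So $x$ and $y$ are linear combinations, with bounded coefficients, of a fixed finite set of primitive integral Lagrangian $g$-vectors.

Every rational Lagrangian is the kernel in homology of some handlebody. For two vectors $x',y'$ in our finite set we therefore have $|x'\wedge\phi_*y'|=\chi(X'\phi Z')$, where $X'$ and $Z'$ are fixed handlebodies. This is at most $C\|\phi\|$, by (F-1) and (3.5). ∎

**Proposition 6.7.** *We have $\sigma>0$ and $\Lambda>\lambda$.*

*Proof.* Fix $t>0$, take $N$ from Lemma 5.4, and mark blocks using $\nu=\nu'_N$. Choose $n$ so large that, with probability at least $1/2$, some marked block occurs within the first $n$ steps.

On this event, condition on the marks and on all steps outside the first marked block. Then $w_n=\phi b\psi$, where $\phi$ and $\psi$ are fixed and $b$ has law $\nu'_N$. Conditionally:

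- $Q_n=Q(\phi\psi)$ with probability at least $1/2$;
- $Q_n\ge Q(\phi\psi)+t$ with probability at least $49/100$;
- $P(w_n)=P(\phi\psi)$ always, because $b$ lies in the Torelli group.

The first two statements show that the conditional variance of $Q_n$ is at least $t^2/5$. Hence $v_n^2\ge t^2/10$. Since $t$ is arbitrary, the sequence $v_n$ is unbounded, and Lemma 6.4 forces $\sigma>0$.

Now put $h_n=\mathbb E\,[Q_n-P(w_n)]$. By Lemma 6.6, $Q-P\ge-C$ everywhere on $G$. The last two statements show that $Q_n-P(w_n)\ge t-C$ with probability at least $1/5$. So $h_n\ge t/5-C$, and the sequence $h_n$ is unbounded above.

On the other hand, $P$ is subadditive, and $\mathbb EQ_n$ is additive up to a bounded error. So there is a constant $C_1$ such that $h_{n+n'}\ge h_n+h_{n'}-C_1$ for all $n,n'$. Choose $n$ with $h_n>C_1$. Then
$$\Lambda-\lambda=\lim_{J\to\infty}\frac{h_{Jn}}{Jn}\ge\frac{h_n-C_1}{n}>0.\qquad∎$$

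*Proof of Theorem 1.* The exponential bound in (1) follows from Lemma 6.3 and Corollary 5.3(2). Almost sure convergence then follows from the Borel–Cantelli lemma. Part (2) follows from Lemma 6.4 and Corollary 5.3(2). By Proposition 6.7, $\sigma>0$ and $\Lambda>\lambda\ge0$. ∎

*Proof of Theorem 2.* The first assertion is part of Proposition 6.7. Put $\epsilon=(\Lambda-\lambda)/4$, and choose $m$ with $\mathbb EP(w_m)<(\lambda+\epsilon)m$. By subadditivity and Hoeffding's inequality, $P(w_n)\le(\lambda+\epsilon)n$ outside an event of exponentially small probability.

Since $X$ and $Z$ are handlebodies, $Y_n=H\phi_0w_n\psi_0\bar H$ for fixed $\phi_0,\psi_0\in G$. So Lemma 6.6 gives
$$\log|\mathrm{Tors}\,H_1(Y_n)|\le P(w_n)+C.$$
By Theorem 1, $\log r(Y_n)\ge(\Lambda-\epsilon)n$ outside another event of exponentially small probability. Outside both events the two logarithms differ by at least $2\epsilon n-C$, which exceeds $\epsilon n$ for large $n$. ∎

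## References

[AMS95] H. Abels, G. Margulis and G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).

[AS05] A. Abrams and S. Schleimer, *Distances of Heegaard splittings*, Geom. Topol. 9 (2005).

[AP10] Y. Ai and T. Peters, *The twisted Floer homology of torus bundles*, Algebr. Geom. Topol. 10 (2010).

[AL19] A. Alishahi and R. Lipshitz, *Bordered Floer homology and incompressible surfaces*, Ann. Inst. Fourier 69 (2019).

[BFP07] N. Broaddus, B. Farb and A. Putman, *The Casson invariant and the word metric in the Torelli group*, C. R. Math. Acad. Sci. Paris 345 (2007).

[Dun] N. Dunfield, *What does a random 3-manifold look like?*, lecture slides, Meta Problem 1, nmd.web.illinois.edu/slides/icerm-prob.pdf.

[Dun20] N. Dunfield, *Floer homology, group orderability, and taut foliations of hyperbolic 3-manifolds*, Geom. Topol. 24 (2020).

[DT06] N. Dunfield and W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

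[DW11] N. Dunfield and H. Wong, *Quantum invariants of random 3-manifolds*, Algebr. Geom. Topol. 11 (2011).

[Gou22] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunis. J. Math. 4 (2022).

[HRW24] J. Hanselman, J. Rasmussen and L. Watson, *Bordered Floer homology for manifolds with torus boundary via immersed curves*, J. Amer. Math. Soc. 37 (2024).

[HM18] M. Hedden and T. Mark, *Floer homology and fractional Dehn twists*, Adv. Math. 324 (2018).

[Hem01] J. Hempel, *3-manifolds as viewed from the curve complex*, Topology 40 (2001).

[Iva92] N. Ivanov, *Subgroups of Teichmüller modular groups*, Amer. Math. Soc., 1992.

[Juh08] A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).

[LOT13] R. Lipshitz, P. Ozsváth and D. Thurston, *A faithful linear-categorical action of the mapping class group of a surface with boundary*, J. Eur. Math. Soc. 15 (2013).

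[LOT14] R. Lipshitz, P. Ozsváth and D. Thurston, *Computing $\widehat{HF}$ by factoring mapping classes*, Geom. Topol. 18 (2014), arXiv:1010.2550.

[LOT15] R. Lipshitz, P. Ozsváth and D. Thurston, *Bimodules in bordered Heegaard Floer homology*, Geom. Topol. 19 (2015).

[LOT18] R. Lipshitz, P. Ozsváth and D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).

[LMW16] A. Lubotzky, J. Maher and C. Wu, *Random methods in 3-manifold theory*, Proc. Steklov Inst. Math. 292 (2016).

[Mah10] J. Maher, *Random Heegaard splittings*, J. Topol. 3 (2010).

[Mas86] H. Masur, *Measured foliations and handlebodies*, Ergodic Theory Dynam. Systems 6 (1986).

[MS20] P. Mathieu and A. Sisto, *Deviation inequalities for random walks*, Duke Math. J. 169 (2020).

[Ni13] Y. Ni, *Nonseparating spheres and twisted Heegaard Floer homology*, Algebr. Geom. Topol. 13 (2013).

[OS04a] P. Ozsváth and Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).

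[OS04b] P. Ozsváth and Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).

[OS04c] P. Ozsváth and Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).

[OS11] P. Ozsváth and Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).

[Riv14] I. Rivin, *Statistics of 3-manifolds occasionally fibering over the circle*, arXiv:1401.5736.

[Via21] G. Viaggi, *Volumes of random 3-manifolds*, J. Topol. 14 (2021).

[Zar10] R. Zarev, *Joining and gluing sutured Floer homology*, arXiv:1010.3496.
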